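\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}

\title{A support theorem for Poisson fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $M$ be a normal complex algebraic variety with a Poisson bracket, and let $f:M\to A$ be a projective morphism with connected fibres. The complex $Rf_*\IC_M$ is a direct sum of shifted simple perverse sheaves \cite{BBD}. We ask for the supports and the local systems of these summands when the fibres of $f$ are isotropic.
\medskip

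Two extreme cases have been treated by unrelated methods. A symplectic resolution is semismall \cite{Kaledin}, so its summands come from the components of maximal dimension of its fibres \cite{BM}. For a Hitchin fibration, the theorem of Ng\^o \cite{Ngo} controls the supports over the elliptic locus. For $\mathrm{GL}(n)$ and a twisting divisor of degree $>2g-2$, Chaudouard and Laumon \cite{CL} proved that the whole base is the only support. They also observed that their estimate gives no such conclusion for the canonical divisor, for which the moduli space is symplectic.
\medskip

Ng\^o's method has since been carried over to singular moduli spaces \cite{MS} and to canonical and logarithmic $G$-Higgs bundles \cite{dCFFM}. The work closest to ours is that of de Cataldo, Kim and Schnell \cite{dCKS}, on Lagrangian fibrations over a smooth base. In all these cases $f$ is equidimensional, and the proof rests on a smooth family of commutative groups over $A$ acting on $M$.
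\medskip

We prove here one theorem which contains both extremes and the cases in between. The varieties may be singular, the dimension of the fibres may jump, the functions on $A$ need not Poisson commute, and no group action is given. Suppose that the Casimirs define a morphism $A\to B$, with finitely many symplectic leaves over each point of $B$. Then \emph{every support $Z$ dominates $B$} and satisfies
$$
2d_Z+r_Z+\dim B=\dim M,
$$
where $d_Z$ is the dimension of the general fibre over $Z$ and $r_Z$ is the rank of the bracket on $Z$. The contribution of $Z$ is the cohomology of an abelian scheme of dimension $\dim Z-\dim B-r_Z$, tensored with a local system of finite monodromy (Theorem \ref{main}). For smooth $M$ this local system is computed by an explicit intersection form (Corollary \ref{form}). The theorem applies in particular to every projective morphism from a symplectic variety whose general fibre is isotropic.
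\medskip

The idea of bounding the amplitude from below by a freeness statement is Ng\^o's; another version of it is in \cite{dCKS}. We obtain freeness for one support at a time, from vector fields and from the intersection forms of de Cataldo and Migliorini \cite{dCM}. The polarization comes from an ample class, as in \cite{AF}. Our treatment of zeros of Hamiltonian fields is modelled on \cite{Kaledin}, and our treatment of isotropy on \cite{Matsushita}.
\medskip

For the Hitchin fibration itself we obtain no new case. We recover the theorem of \cite{CL} for logarithmic twists, without a Severi inequality, and we do not answer the question on the canonical divisor with which \cite{CL} ends.

\section{Poisson fibrations}

Varieties are irreducible and quasi-projective over $\mathbb C$, and subvarieties are closed unless otherwise stated. Fibres carry their reduced structure. Cohomology has rational coefficients. A point is general if it lies in a suitable dense Zariski open subset.
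\medskip

A local function $\varphi$ on a Poisson variety has a Hamiltonian vector field $\xi_\varphi=\{\varphi,\cdot\}$, which has a local analytic flow. The symplectic leaves are the orbits of these flows. A Zariski closed subset is called Poisson if the flows preserve it, or equivalently if the $\xi_\varphi$ preserve its ideal. Intersections and irreducible components of Poisson subsets are Poisson. On a leaf $S$ with symplectic form $\sigma_S$, we have $\sigma_S(\xi_\varphi,\cdot)=d\varphi|_S$.

\begin{definition}
A Poisson fibration over $B$ is a diagram of varieties
$$
M\xrightarrow{\ f\ }A\xrightarrow{\ c\ }B
$$
in which $M$ is normal and Poisson, $f$ is projective with $f_*\cO_M=\cO_A$, $c$ is dominant, the functions coming from $B$ are Casimirs, and:
\begin{itemize}
\item[\rm(P1)] each fibre $M_t$ of $cf$ is a finite union of symplectic leaves;
\item[\rm(P2)] for each leaf $S$ and each $a\in A$, every subvariety of $f^{-1}(a)\cap S$ is isotropic in $S$ at its smooth points.
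\end{itemize}
\end{definition}

We fix such a diagram and put $m=\dim M$. The bracket descends to $A$. For a function $\varphi$ on $A$, we write $\xi_\varphi$ both for its Hamiltonian field on $A$ and for that of $\varphi\circ f$ on $M$.
\medskip

For a Poisson subvariety $Z\subset A$, let $d_Z$ be the dimension of $f^{-1}(a)$ and $r_Z$ the rank of the Poisson bivector at $a$, for general $a\in Z$. Put
$$
b_Z=\dim\overline{c(Z)},\qquad k_Z=\dim Z-b_Z-r_Z .
$$

\begin{definition}
A Poisson subvariety $Z\subset A$ is relevant if it dominates $B$ and $2d_Z+r_Z+\dim B=m$.
\end{definition}

A subvariety $W\subset M$ lies in a smallest Poisson subset $Y$, which is irreducible. We call $Y$ the hull of $W$. Let $Y^\circ$ be the open subset of the smooth locus of $Y$ on which the bivector and the differential of $cf|_Y$ both have maximal rank.

\begin{lemma}\label{hull}
The subvariety $W$ meets $Y^\circ$, and $\overline{cf(W)}=\overline{cf(Y)}$. The leaf $S$ through a point $x\in Y^\circ$ is open in the fibre of $cf|_{Y^\circ}$, so that
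$$
T_xS=\ker\bigl(d(cf)|_{T_xY}\bigr).
$$
\end{lemma}

\begin{proof}
The closed subsets $Y\setminus Y^\circ$ and $(cf)^{-1}(\overline{cf(W)})$ are Poisson. The first two assertions therefore follow from the minimality of $Y$. The fibres of $cf|_{Y^\circ}$ are smooth and are foliated by leaves of constant dimension. By (P1) there are finitely many of these leaves in each fibre, so they are open in it.
\end{proof}

\section{Symplectic varieties}

Recall \cite{Beauville} that a normal variety is symplectic if its smooth locus carries a symplectic form which extends to a resolution. Such a variety is Poisson, and it has rational singularities and trivial dualizing sheaf. For fibrations of symplectic varieties, the two conditions above reduce to a condition on the general fibre.

\begin{proposition}\label{symplectic}
Suppose that each $M_t$ is a symplectic variety for the induced bracket, and that the general fibre of $M_t\to f(M_t)$ is isotropic. Then {\rm(P1)} and {\rm(P2)} hold.
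\end{proposition}

\begin{proof}
Condition (P1) is \cite[Theorem 2.3]{Kaledin}, which also shows that the leaves are smooth and locally closed.

Let $\mu:\widetilde M\to M_t$ be a functorial resolution and $\widetilde\sigma$ the extension of the symplectic form. We have $R\mu_*\cO_{\widetilde M}=\cO_{M_t}\cong R\mu_*\omega_{\widetilde M}$. Hence $R^2(f\mu)_*\cO_{\widetilde M}$ is torsion-free on $f(M_t)$, by Koll\'ar's theorem \cite[Theorem 2.1]{Kollar1}. The complex conjugate of $\widetilde\sigma$ defines an analytic section of this sheaf which vanishes generically, and so vanishes. By Hodge theory, $\widetilde\sigma$ pulls back to zero on every smooth projective variety mapping to a fibre of $f\mu$. Thus all subvarieties of these fibres are isotropic for $\widetilde\sigma$.

Let $S$ be a leaf. Let $\widetilde S$ be the smooth locus of a component of $\mu^{-1}(S)$ which dominates $S$. Each Hamiltonian field $\xi_\varphi$ of $M_t$ lifts to a field $\widetilde\xi_\varphi$ on $\widetilde M$, tangent to $\widetilde S$, and $\widetilde\sigma(\widetilde\xi_\varphi,\cdot)=d(\varphi\circ\mu)$ by density. The flows are transitive on $S$ and $\mu$ is proper, so $\widetilde S\to S$ is a surjective submersion.

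The tangent spaces of $\widetilde S$ are spanned by the $\widetilde\xi_\varphi$ and by vertical vectors, and $\widetilde\sigma$ vanishes on pairs of vertical vectors. Therefore $\widetilde\sigma|_{\widetilde S}=\mu^*\sigma_S$. A subvariety of $f^{-1}(a)\cap S$ has its preimage in a fibre of $f\mu$, so it is isotropic.
\end{proof}

The general fibre is isotropic whenever $\widetilde\sigma$ is the differential of a holomorphic $1$-form. By Cartan's formula, this is the case when the symplectic form has nonzero weight under an action of $\mathbb G_m$. With $B$ a point, the proposition thus covers symplectic resolutions, Lagrangian fibrations, and the affinization of every semiprojective symplectic variety of positive weight \cite{HRV}.

\section{Reminders on perverse sheaves}\label{reminders}

Intersection complexes are normalized to be perverse. The support condition for $\IC_M$ reads
\begin{equation}\label{support}
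\cH^{-m}(\IC_M)=\Q_M,\qquad \dim\operatorname{Supp}\cH^q(\IC_M)<-q\quad\text{for }q>-m,
\end{equation}
and $\cH^q(\IC_M)=0$ for $q<-m$.

A semisimple complex $K$ on $A$ can be written
$$
K\cong\bigoplus_Z\bigoplus_j\IC_Z\bigl(L_Z^j(K)\bigr)[-j],
$$
where $L^j_Z(K)$ is a local system on a dense open subset of the subvariety $Z$. The supports of $K$ are the $Z$ with $L^\bullet_Z(K)\neq0$.

\begin{theorem}[Beilinson, Bernstein, Deligne and Gabber \cite{BBD}]
For $f$ projective, $K=Rf_*\IC_M$ is semisimple. If $\eta$ is the class of an $f$-ample line bundle, then $\eta^j:L_Z^{-j}(K)\to L_Z^j(K)$ is an isomorphism for all $j\geq0$.
\end{theorem}

Let $i:Z\to A$ be a subvariety of dimension $z$, let $a\in Z$ be general, and put $F=f^{-1}(a)$. The following description underlies the intersection forms of \cite{dCM}.

\begin{lemma}\label{image}
For $K$ semisimple, the stalk $L^j_Z(K)_a$ is the image of
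$$
\cH^{j-z}(i^!K)_a\longrightarrow\cH^{j-z}(i^*K)_a .
$$
\end{lemma}

\begin{proof}
The map is additive in $K$. It is an isomorphism on the summands with support $Z$. If $P$ is a simple perverse sheaf with another support, then near $a$ the complex $i^*P$ lies in degrees $<-z$ and $i^!P$ lies in degrees $>-z$. The map is therefore zero on the other summands.
\end{proof}

Let $\mathcal K$ be a complex on $M$ with $Rf_*\mathcal K$ semisimple. By the lemma, cup product makes $L^\bullet_Z(Rf_*\mathcal K)_a$ a graded module over $H^\bullet(F)$. This module is additive in $\mathcal K$.

Suppose that $M$ is smooth. Choose $z$ functions on $A$ which vanish at $a$ and are local coordinates on $Z$. Near $F$, their common zero locus in $M$ is a smooth slice $M'$ of dimension $m-z$. For $K=Rf_*\Q[m]$, the map of the lemma is
\begin{equation}\label{slice}
H^s_F(M')\longrightarrow H^s(F),\qquad s=m-z+j .
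\end{equation}

\begin{lemma}\label{poisson}
For a Poisson fibration, the supports of $Rf_*\IC_M$ and the closures of the sets $\operatorname{Supp}\cH^q(\IC_M)$ are Poisson.
\end{lemma}

\begin{proof}
Local analytic automorphisms of $M$ preserve $\IC_M$, which gives the second assertion. Let $\varphi$ be a function near $a\in A$. Since $f$ is proper, the flow of $\xi_\varphi$ is defined for small times on the preimage of a neighbourhood of $a$, and it covers the flow on $A$. The latter therefore preserves $Rf_*\IC_M$. It then preserves the union of the supports of any given dimension, and hence each support.
\end{proof}

\section{Dimension of the fibres}

The next inequality contains the semismallness of symplectic resolutions and the bound on the fibres of a Lagrangian fibration.

\begin{proposition}\label{dimension}
Let $Z\subset A$ be a Poisson subvariety. Let $W\subset M$ be a subvariety with $f(W)=Z$, let $Y$ be its hull, and put $d_W=\dim W-\dim Z$. Then
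$$
2d_W+r_Z+b_Z\leq\dim Y .
$$
If $2d_W+r_Z+b_Z=m$, then $Y=M$, $d_W=d_Z$ and $Z$ is relevant.
\end{proposition}

\begin{proof}
Let $x$ be a general point of $W$, let $a=f(x)$, and let $S$ be the leaf through $x$. By Lemma \ref{hull}, $\dim S=\dim Y-b_Z$, and $W\cap f^{-1}(a)$ is contained in $S$ near $x$. Its tangent space $I$ has dimension $d_W$ and is isotropic by (P2).

For a function $\varphi$ on $A$, the vector $\xi_\varphi(x)$ is orthogonal to $I$, because $d(\varphi\circ f)$ vanishes on $I$. The map $df$ kills $I$ and sends the $\xi_\varphi(x)$ onto a space of dimension $r_Z$. The orthogonal of $I$ in $T_xS$ therefore satisfies
$$
\dim S-d_W=\dim I^\perp\geq d_W+r_Z .
$$
This is the inequality.

If the left-hand side of the inequality equals $m$, then $Y=M$, and $b_Z=\dim B$ by Lemma \ref{hull}. Applying the inequality to all components of $f^{-1}(Z)$ which dominate $Z$ gives $d_W=d_Z$.
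\end{proof}

\section{Symmetries}

Let $Z\subset A$ be a subvariety, let $a\in Z$, and put $F=f^{-1}(a)$. Consider vector fields on the preimage of a Zariski neighbourhood of $a$ which preserve the ideals $\mathcal I_Z\cO_M$ and $\mathfrak m_a\cO_M$. We call a finite-dimensional space of such fields \emph{free at $a$} if none of its nonzero elements vanishes at any point of $F$.

The following proposition takes the place of the Severi inequality.

\begin{proposition}\label{fields}
If $Z$ is Poisson and $a\in Z$ is general, there is a space of vector fields of dimension $k_Z$ which is free at $a$.
\end{proposition}

\begin{proof}
By Lemma \ref{hull} and noetherian induction, $f^{-1}(Z)$ is a finite union of smooth locally closed subvarieties $W^\circ$, each contained in the open part $Y^\circ$ of the hull of its closure. Since $a$ is general, we may assume that each $W^\circ$ which meets $F$ is submersive over $Z$.

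Let $T=\ker(dc|_{T_aZ})$, which has dimension $\dim Z-b_Z$. The functions on $B$ are Casimirs, so the bivector at $a$ lies in $\bigwedge^2T$. Its kernel in $T^*$ has dimension $k_Z$. Choose a space $\Phi$ of functions near $a$ which maps isomorphically onto this kernel under $\varphi\mapsto d\varphi|_T$. For $\varphi\in\Phi$, the field $\xi_\varphi$ on $A$ is tangent to $Z$ and vanishes at $a$. On $M$ it therefore preserves the two ideals.

Suppose that $\xi_\varphi$ vanishes at a point $x\in F$, and let $W^\circ\subset Y^\circ$ be the piece containing $x$. Any $w\in T$ lifts to a vector $\widetilde w\in T_xW^\circ$. This vector is killed by $d(cf)$, so by Lemma \ref{hull} it is tangent to the leaf $S$ through $x$. Hence
$$
d\varphi(w)=\sigma_S(\xi_\varphi(x),\widetilde w)=0 .
$$
Thus $d\varphi|_T=0$ and $\varphi=0$.
\end{proof}

The next result involves no Poisson structure. It is proved in Section \ref{prooffree}.

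\begin{theorem}\label{free}
Let $f:M\to A$ be a surjective projective morphism of varieties with connected fibres, and let $Z\subset A$ be a subvariety. There are a dense open subset $Z^\circ\subset Z$ and an abelian scheme $P\to Z^\circ$, of some relative dimension $h$, with the following properties. Let $V$ be the local system with stalks $H_1(P_a)$.
\begin{itemize}
\item[\rm(i)] $L_Z^\bullet(Rf_*\IC_M)$ is a graded module over $\bigwedge^\bullet V$, with $V$ in degree $1$, and its stalks are free modules.
\item[\rm(ii)] For $a\in Z^\circ$, the fibre $f^{-1}(a)$ contains an abelian variety isogenous to $P_a$.
\item[\rm(iii)] A space of vector fields which is free at a point of $Z^\circ$ has dimension at most $h$.
\end{itemize}
\end{theorem}

\section{The main theorem}

For general $a\in Z$, the space $H^{2d_Z}(f^{-1}(a))$ has a basis indexed by the components of dimension $d_Z$ of the fibre. So $R^{2d_Z}f_*\Q$ is a permutation local system on a dense open subset of $Z$.

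\begin{theorem}\label{main}
Let $f:M\to A$ be a Poisson fibration over $B$. Every support $Z$ of $Rf_*\IC_M$ is relevant; in particular it dominates $B$. Moreover
$$
Rf_*\IC_M\cong\bigoplus_Z\ \bigoplus_{i=0}^{2k_Z}\IC_Z\Bigl(\textstyle\bigwedge^iV_Z\otimes L_Z\Bigr)[k_Z-i].
$$
Here $V_Z$ is the first homology of an abelian scheme of relative dimension $k_Z$ over a dense open subset of $Z$, and $L_Z$ is a direct summand of the permutation local system $R^{2d_Z}f_*\Q$ on that subset.
\end{theorem}

\begin{proof}
Let $Z$ be a support. It is Poisson by Lemma \ref{poisson}. Put $z=\dim Z$, $k=k_Z$ and $L^j=L_Z^j(Rf_*\IC_M)$. Let $a\in Z$ be general and $F=f^{-1}(a)$. Let $n^+$ be the largest $j$ with $L^j\neq0$. By hard Lefschetz, the smallest is $-n^+$.
\medskip

By Theorem \ref{free}, $L^\bullet_a$ is a nonzero free module over an exterior algebra on $2h$ generators of degree $1$. So $2n^+\geq2h$. Proposition \ref{fields} and Theorem \ref{free}(iii) give $h\geq k$. Hence
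\begin{equation}\label{lower}
n^+\geq h\geq k .
\end{equation}

In the other direction, $L^j_a$ is a direct summand of $H^{j-z}(F,\IC_M)$. We bound this group with the spectral sequence
$$
E_2^{p,q}=H^p(F,\cH^q(\IC_M))\Longrightarrow H^{p+q}(F,\IC_M).
$$
Let $Y_q$ be the closure of the support of $\cH^q(\IC_M)$. If $E_2^{p,q}\neq0$, then $p\leq2d_W$ for some component $W$ of $f^{-1}(Z)\cap Y_q$ which dominates $Z$. Since $Y_q$ is Poisson, it contains the hull of $W$. As $r_Z+b_Z=z-k$, Proposition \ref{dimension} and (\ref{support}) give
$$
p+q\leq2d_W+q\leq\dim Y_q+q+k-z\leq k-z .
$$
The last inequality is strict unless $q=-m$. Consequently $H^{j-z}(F,\IC_M)=0$ for $j>k$, and the edge map
\begin{equation}\label{edge}
H^{m+k-z}(F,\Q)\longrightarrow H^{k-z}(F,\IC_M)
\end{equation}
is surjective.
\medskip

Together with (\ref{lower}), this forces $n^+=h=k$. The target of (\ref{edge}) is then nonzero, so some component $W$ of $f^{-1}(Z)$ dominating $Z$ has $2d_W=m+k-z$. By the second part of Proposition \ref{dimension}, $Z$ is relevant and $m+k-z=2d_Z$.

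A free graded module over $\bigwedge^\bullet V_a$ which lies in degrees $-k,\dots,k$ is generated in degree $-k$. Multiplication therefore gives isomorphisms of local systems
$$
\textstyle\bigwedge^iV\otimes L^{-k}\xrightarrow{\ \sim\ }L^{i-k}.
$$
Put $V_Z=V$ and $L_Z=L^{-k}\cong L^k$. The maps (\ref{edge}) are the stalks of a morphism of local systems, so $L^k$ is a quotient of $R^{2d_Z}f_*\Q$. It is a direct summand because the monodromy is finite.
\end{proof}

Thus $Rf_*\IC_M$ is determined by its restriction over any dense open subset of $B$, although $M\to B$ need not be smooth.

\begin{corollary}\label{full}
The general fibre of $f$ is an abelian variety. Suppose moreover that, over some dense open subset of $B$, all fibres of $f$ are irreducible of dimension $d_A$. Then $A$ is the only support, and
$$
Rf_*\IC_M\cong\bigoplus_{i=0}^{2d_A}\IC_A(R^if_*\Q)[d_A-i],
$$
where $R^if_*\Q$ is restricted to a dense open subset of $A$.
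\end{corollary}

\begin{proof}
The base $A$ is always a support, so it is relevant and $k_A=d_A$. The general fibre is normal and connected, hence irreducible. By Theorem \ref{free}(ii) it contains an abelian variety of dimension $d_A$, so it equals this abelian variety. In particular $\IC_A[-d_A]$ is a summand of $Rf_*\IC_M$.

Let $Z\neq A$ be a support and $a\in Z$ a general point. Since $Z$ dominates $B$, the fibre $F$ is irreducible of dimension $d_A$. By (\ref{edge}), the space $H^{2d_A-m}(F,\IC_M)$ has dimension at most $1$. But it contains the direct sum of $(L_Z)_a\neq0$ and of $\cH^{-\dim A}(\IC_A)_a=\Q$. This is a contradiction.
\end{proof}

Neither (P1) nor (P2) can be dropped. With $B$ a point, the projection $\mathbb P^1\times\mathbb A^1\to\mathbb A^1$ with bivector $x\partial_x\wedge\partial_y$ satisfies only (P2). The map from a K3 surface to a point satisfies only (P1). In neither case is the general fibre an abelian variety.
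\medskip

When $M$ is smooth we can say exactly which relevant subvarieties are supports. Let $Z$ be relevant and $a\in Z$ general. The slice $M'$ of Section \ref{reminders} has dimension $2d_Z-k_Z$. On the space $H_{2d_Z}(F)$, spanned by the components of dimension $d_Z$ of $F$, intersection in $M'$ defines a bilinear form
$$
Q_Z(C,C')=\deg\bigl(\eta^{k_Z}\cdot C\cdot C'\bigr).
$$

\begin{corollary}\label{form}
Suppose that $M$ is smooth. A subvariety $Z\subset A$ is a support if and only if it is relevant and $Q_Z\neq0$. In that case $L_Z$ is the quotient of the permutation local system by the radical of $Q_Z$.
\end{corollary}

\begin{proof}
Let $Z$ be relevant and $k=k_Z$. For $j=-k$, the source of (\ref{slice}) is $H_{2d_Z}(F)$ by duality, and its image is $L_a^{-k}$. By hard Lefschetz, $\eta^k$ maps this image injectively into $H^{2d_Z}(F)$. The composite $H_{2d_Z}(F)\to H^{2d_Z}(F)$ is the form $Q_Z$. Hence $L_a^{-k}=H_{2d_Z}(F)/\operatorname{rad}Q_Z$. By Theorem \ref{main}, $Z$ is a support exactly when this space is nonzero.
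\end{proof}

For a symplectic resolution all the $k_Z$ of the supports vanish, and $Q_Z$ is the usual intersection form of a semismall map. For a reducible fibre of an elliptic K3 surface, it is the form of Zariski's lemma.
\medskip

\noindent\emph{Variant.} Suppose that $M$ is smooth. Then (P2) may be replaced, in Theorem \ref{main} and its corollaries, by
\begin{itemize}
\item[(P2$'$)] the bracket on $A$ is zero, and all fibres of $f$ have dimension at most $\frac12(m-\dim B)$.
\end{itemize}
Indeed, (P2) was used only through Proposition \ref{dimension}, and only $q=-m$ occurs in the spectral sequence. Under (P2$'$) we have $2d_W+r_Z+b_Z\leq m-\dim B+b_Z\leq m$. Equality implies that $d_W=d_Z$ and that $Z$ is relevant, which is all that was needed.

\section{Proof of the freeness theorem}\label{prooffree}

We now prove Theorem \ref{free}. Throughout, $a$ is a general point of $Z$, $F=f^{-1}(a)$, and $L$ is the stalk at $a$ of $L^\bullet_Z(Rf_*\IC_M)$.
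\medskip

\emph{Reduction to a divisor with normal crossings.} Suppose first that $Z\neq A$. Let $\mu:\widetilde M\to M$ be a functorial resolution, followed by a functorial principalization of $\mathcal I_Z\cO_{\widetilde M}$ \cite{Kollar2}. The preimage $E$ of $Z$ is a divisor with simple normal crossings, with components $E_i$. All intersections of the $E_i$ are smooth over a neighbourhood of $a$ in $Z$. Write $E_a$ and $E_{i,a}$ for the fibres, and put $\mathcal N_i=\cO(E_i)|_{E_a}$.

Let $\widetilde L$ be the stalk at $a$ of $L_Z^\bullet(R(f\mu)_*\Q[m])$. The complex $\IC_M$ is a direct summand of $R\mu_*\Q[m]$. So $L$ is a direct summand of $\widetilde L$ as a graded $H^\bullet(F)$-module.

By (\ref{slice}), $\widetilde L$ is, up to a shift, the image of the maps
$$
H^s_{E_a}(\widetilde M')\longrightarrow H^s(E_a).
$$
These are morphisms of mixed Hodge structures. By \cite[\S8.2]{Deligne}, the source has weights $\geq s$, and its part of weight $s$ is the image of $\bigoplus_iH^{s-2}(E_{i,a})$. The target has weights $\leq s$, and its quotient of weight $s$ injects into $\bigoplus_iH^s(E_{i,a})$. By strictness, $\widetilde L$ is identified with the image of
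$$
\beta:\bigoplus_iH^{\bullet-2}(E_{i,a})\longrightarrow\bigoplus_jH^\bullet(E_{j,a}).
$$
For $i=j$, the component of $\beta$ is cup product with $c_1(\mathcal N_i)$. For $i\neq j$, it is restriction to $E_{i,a}\cap E_{j,a}$ followed by the Gysin map.

If $Z=A$, let $\mu$ be a functorial resolution and put $E=\widetilde M$. Then $\widetilde L=H^\bullet(E_a)$. In what follows one takes $\beta$ to be the identity and omits the $\mathcal N_i$.
\medskip

\emph{The group.} Consider the triples consisting of an automorphism $u$ of $F$, an automorphism $\widetilde u$ of $E_a$ with $\mu\widetilde u=u\mu$, and isomorphisms $\widetilde u^*\mathcal N_i\cong\mathcal N_i$. Since $F$ and $E_a$ are projective, they form a group scheme locally of finite type. Let $G$ be its identity component. It is an algebraic group, and it preserves each $E_{i,a}$.

Let $\overline G$ be the image of $G$ in $\operatorname{Aut}(F)$. Let $\overline G^{\mathrm{aff}}$ be its largest connected affine subgroup, and put
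$$
P_a=\overline G/\overline G^{\mathrm{aff}},\qquad h=\dim P_a .
$$
The same construction can be made at the generic point of $Z$ and spread out. So, over a dense open subset $Z^\circ$, the groups $G$ form a smooth group scheme and the $P_a$ form an abelian scheme $P$.

The stabilizer $H\subset\overline G$ of a point $x\in F$ is affine (compare \cite{BSU}). Indeed, the largest anti-affine subgroup of $H$ acts trivially on the finite-dimensional spaces $\cO_{F,x}/\mathfrak m_x^n$, hence on all components of $F$ through $x$. It then fixes a point of each adjacent component. Since $F$ is connected, it acts trivially on $F$, and so it is trivial.

Let $O=\overline G/H$ be a closed orbit in $F$. By the theorem of Borel and Remmert, $O\cong O'\times O''$, where $O'$ is the Albanese variety of $O$ and $O''$ is a flag variety. The variety $O'$ is the quotient of $P_a$ by the image of $H$, and this image is finite. So $P_a\to O'$ is an isogeny, which proves (ii).
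\medskip

\emph{Contractions.} Let $\gamma\in H_1(G)$ and let $T$ be a space with an action of $G$. Pullback by the action, followed by slant product with $\gamma$, is an operator
$$
\iota_\gamma:H^s(T)\longrightarrow H^{s-1}(T).
$$
It is an odd derivation. These operators anticommute, since the Pontryagin algebra of a connected Lie group is graded commutative. They commute with pullback by equivariant maps, and with Gysin maps of equivariant embeddings. They kill the Chern class of a linearized line bundle, in particular $c_1(\mathcal N_i)$. Hence $\iota_\gamma$ commutes with $\beta$, and acts on $\widetilde L$.

Let $\eta\in H^2(F)$ be the class of an $f$-ample line bundle, and put
$$
\alpha_\gamma=\iota_\gamma\eta\in H^1(F).
$$
Since $F$ is connected, $\iota_{\gamma'}\alpha_\gamma\in H^0(F)$ is a number $e(\gamma',\gamma)$. On $\widetilde L$ we have
\begin{equation}\label{clifford}
\iota_{\gamma'}\,\alpha_\gamma+\alpha_\gamma\,\iota_{\gamma'}=e(\gamma',\gamma).
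\end{equation}

We compute $e$ by restriction to $O$. The group $G$ acts on $O$ through $O'\times\operatorname{Aut}^0(O'')$, and the second factor is semisimple, so its rational $H_1$ is zero. Thus $e$ is, up to sign, the pullback of the Riemann form of the ample class $\eta|_{O'}$. The map $H_1(G)\to H_1(P_a)=V_a$ is surjective, and $H_1(P_a)\cong H_1(O')$. So $e$ comes from a nondegenerate form on $V_a$.

Suppose that $\gamma$ maps to zero in $V_a$. Its image in $H_1(\overline G)$ comes from $H_1(\overline G^{\mathrm{aff}})$, which has weight $-2$. Hence $\alpha_\gamma$ has weight $0$, and it vanishes on the smooth projective varieties $E_{i,a}$. The action of the $\alpha_\gamma$ on $\widetilde L$ and on $L$ therefore factors through $\bigwedge^\bullet V_a$. All the maps involved are locally constant in $a$, so we obtain the module structure of (i).
\medskip

\emph{Freeness.} Choose $\gamma_1,\dots,\gamma_{2h}$ lifting a basis of $V_a$, and $\gamma'_1,\dots,\gamma'_{2h}$ with $e(\gamma'_i,\gamma_j)=\delta_{ij}$. By (\ref{clifford}), the operators $\alpha_{\gamma_j}$ and $\iota_{\gamma'_i}$ make $\widetilde L$ a module over the Clifford algebra $\operatorname{End}(\bigwedge^\bullet V_a)$. Every such module is a sum of copies of $\bigwedge^\bullet V_a$. So $\widetilde L$ is free over $\bigwedge^\bullet V_a$. Since this ring is local, the direct summand $L$ is free as well. This proves (i).
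\medskip

\emph{Vector fields.} Let $\mathfrak v$ be free at $a$, and let $\xi\in\mathfrak v$. The field $\xi$ preserves $\mathcal I_Z\cO_M$. By functoriality of $\mu$, it lifts to a field $\widetilde\xi$ on $\widetilde M$ which is tangent to each $E_i$ (see \cite[\S4]{GKK}). In particular $\widetilde\xi$ acts on the sheaves $\cO(E_i)$.

The fields $\xi$ and $\widetilde\xi$ preserve the ideals generated by $\mathfrak m_a$, and hence their radicals. They therefore act on $F$, on $E_a$ and on the $\mathcal N_i$, and define an element of $\operatorname{Lie}G$. We obtain a linear map
$$
\mathfrak v\longrightarrow\operatorname{Lie}\overline G\longrightarrow\operatorname{Lie}P_a .
$$
If $\xi$ is in its kernel, then $\xi|_F$ belongs to the Lie algebra of a Borel subgroup of $\overline G^{\mathrm{aff}}$. By Borel's fixed point theorem, $\xi$ vanishes at some point of $F$. So $\xi=0$, and $\dim\mathfrak v\leq h$. This proves (iii). \qed

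\section{The case of the Hitchin fibration}

Let $X$ be a smooth connected projective curve of genus $g$, and let $D$ be an effective divisor of degree $d>0$. Assume that
$$
\cO_X(D)\cong\Omega^1_X(\Delta)
$$
with $\Delta$ reduced, effective and nonempty. Such a $\Delta$ exists as soon as $d\geq4g-2$. Let $N$ be the moduli space of stable pairs $(\mathcal E,\theta:\mathcal E\to\mathcal E(D))$ of rank $n$ and of degree prime to $n$. It is smooth of dimension $n^2d+1$. The Hitchin morphism
$$
f:N\longrightarrow\mathbb A_n=\bigoplus_{i=1}^nH^0(X,\cO_X(iD))
$$
is projective, with connected fibres of dimension $d_f=n(g-1)+\frac{n(n-1)}2d+1$ (see \cite{Nitsure} and \cite[\S\S7--8]{CL}).

Let $c$ send a point of $\mathbb A_n$ to the characteristic polynomials of the residues of $\theta$ at the points of $\Delta$. By Riemann--Roch, its image $B$ is the hyperplane on which the traces add up to zero. So $\dim B=n(d-2g+2)-1$, and
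$$
2d_f+\dim B=\dim N .
$$

By Bottacin \cite{Bottacin} and Markman \cite{Markman}, $N$ is Poisson and the functions on $\mathbb A_n$ Poisson commute. Thus (P2$'$) holds. Let $\mathcal C$ be the complex $\mathcal End(\mathcal E)\to\mathcal End(\mathcal E)(D)$ given by $\operatorname{ad}\theta$. Up to sign, the bivector is the natural map $\mathbb H^1(\mathcal C(-\Delta))\to\mathbb H^1(\mathcal C)$. Its image is the kernel of
$$
\mathbb H^1(\mathcal C)\longrightarrow\bigoplus_{x\in\Delta}\operatorname{coker}(\operatorname{ad}\operatorname{Res}_x\theta),
$$
which is the tangent space of the locus where the residues have fixed conjugacy classes. The leaves are therefore the connected components of these loci. So the functions on $B$ are Casimirs, and (P1) holds because a characteristic polynomial determines finitely many conjugacy classes.

\begin{corollary}[Chaudouard and Laumon \cite{CL}]
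Under these assumptions, $\mathbb A_n$ is the only support of $Rf_*\Q$.
\end{corollary}

\begin{proof}
We use the genericity argument familiar from parabolic Higgs bundles. If a spectral curve is not integral, its equation has a factor of degree $n'$ with $0<n'<n$. Apply the residue theorem to the trace of this factor. It shows that one can choose $n'$ eigenvalues at each point of $\Delta$ so that the total sum is zero. This is a proper closed condition on $B$.

Outside it, all spectral curves are integral. The fibres are then their compactified Jacobians \cite{BNR}, which are irreducible because the singularities are planar \cite{AIK}. Corollary \ref{full} applies.
\end{proof}

Suppose finally that $D$ is canonical and $g\geq2$. Then $N$ is symplectic and $B$ is a point, so the condition of dominating $B$ says nothing. This accounts for the difference between the two cases noted in \cite[\S11]{CL}. Every subvariety $Z$ of the base is now relevant, with $k_Z=\dim Z$, and it is a support exactly when $Q_Z\neq0$. We have not computed these forms. The supports which meet the locus of reduced spectral curves are determined in \cite{dCHM}; for degree zero, see \cite{Chen}.

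\end{document}
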